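\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cZ{\mathcal{Z}}
\def\eps{\varepsilon}
\def\indc{\mathbf{1}}

\begin{document}

\title[A proof without collision trees]{From hard disks to the linearized Boltzmann equation: a proof without collision trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Bodineau, Gallagher and Saint-Raymond which derives the linearized Boltzmann equation, for all kinetic times, from a system of $N$ hard disks of diameter $\eps$ with $N\eps=\alpha$. We add two particles to the equilibrium gas and estimate the probability that their effects fail to add up. Because collisions are binary, this probability satisfies a closed linear inequality, which is enough to close the first BBGKY equation. No series expansion, pruning procedure or analysis of multiple recollisions is needed. For fixed $\alpha$ and fixed time, the rate $(\log\log N)^{-1/2}$ improves to $N^{-\gamma}$ for every $\gamma<1/2$.
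\end{abstract}

\maketitle

\section{Introduction to the problem and statement of the result}

Hilbert's sixth problem asks, among other things, for a passage from the mechanics of atoms to the equations of fluids, with Boltzmann's equation as a halfway point. Lanford \cite{Lanford} justified the first half of this passage for a fraction of the mean free time (see also \cite{CIP,GSRT}). His method expands the marginals of the particle system over collision trees. Near equilibrium it gives the linearized Boltzmann equation, again for short times \cite{BLLS}.

Bodineau, Gallagher and Saint-Raymond \cite{BGSR} removed this time restriction in dimension two, and so reached the acoustic and Stokes-Fourier equations. Their proof combines the pruning of collision trees from \cite{BGSR1}, an $L^2$ cumulant expansion, and a classification of the trajectories with two recollisions. With Simonella they later found a simpler duality method \cite{BGSS}, from which Le Bihan \cite{LeBihan} removed the use of billiard theory. These last two papers treat the covariance of the grand canonical gas in dimension $d\geq3$. Far from equilibrium, long times were reached by Deng, Hani and Ma \cite{DHM}, and the corresponding fluctuations are studied in \cite{OAI}.

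All these long-time proofs expand over collision histories, cut time into layers, and control the growth of the histories from one layer to the next. We prove the theorem of \cite{BGSR} without any of these steps.

\subsection{Setting of the problem}

\subsubsection{The model}

Let $\T^2=\R^2/\Z^2$ and $\D=\T^2\times\R^2$, with points $z=(x,v)$. For $x\in\T^2$, $|x|$ is the distance to the origin. Disks of diameter $\eps$ move freely between collisions. A collision with unit normal $\nu$ changes the velocities $(v,v_1)$ into
\begin{equation}\label{scattering}
v'=v+\big((v_1-v)\cdot\nu\big)\nu\,,\qquad v_1'=v_1-\big((v_1-v)\cdot\nu\big)\nu\,.
\end{equation}
We shall compare systems with different numbers $n$ of disks of the same diameter. The phase space $\cD^n\subset\D^n$ consists of the configurations such that $|x_i-x_j|\geq\eps$ for $i\neq j$, every pair in contact being precollisional: $(x_i-x_j)\cdot(v_i-v_j)<0$. We denote by $\Phi_t$ the \emph{backward} flow on $\cD^n$, so that $\Phi_tZ$ is the configuration $t$ units of time earlier. With this convention it is right-continuous in $t$.

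Fix $\beta>0$ and set
$$
M(v):=\frac\beta{2\pi}e^{-\beta|v|^2/2}\,,\qquad \bP_n:=\big(M(v)\,dxdv\big)^{\otimes n}\,,\qquad \cZ_n:=\bP_n(\cD^n)\,.
$$
We write $\bE_n$ for the expectation under the product measure $\bP_n$, and $\|\cdot\|_p$ for the norm of $L^p(\D,M\,dxdv)$. Throughout the paper,
\begin{equation}\label{scaling}
N\eps=\alpha\geq1\,,\qquad N\geq8\alpha^2\,,\qquad T\geq1\,.
\end{equation}

\subsubsection{Initial data and the linearized equation}

Let $g_0$ be a function on $\D$, possibly depending on $\alpha$, such that
\begin{equation}\label{data}
\int_\D g_0M\,dz=0\,,\qquad \|g_0\|_{\rm Lip}:=\|g_0\|_\infty+\|\nabla_xg_0\|_\infty<\infty\,.
\end{equation}
As in \cite{BGSR}, we consider the solution $f_N(t)=f_{N,0}\circ\Phi_t$ of the Liouville equation with datum
$$
f_{N,0}(z_1,\dots,z_N):=\cZ_N^{-1}\,\indc_{\cD^N}\,M^{\otimes N}\sum_{i=1}^Ng_0(z_i)\,.
$$
It is extended by zero outside $\cD^N$, and $f_N^{(1)}:=\int f_N\,dz_2\dots dz_N$ is its first marginal. For a given velocity $v$ we abbreviate
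$$
dB:=\big((v_1-v)\cdot\nu\big)_+M(v_1)\,d\nu\,dv_1\,.
$$
Let $g_\alpha$ be the solution, with datum $g_0$, of the linearized Boltzmann equation
\begin{equation}\label{LB}
\begin{gathered}
(\partial_t+v\cdot\nabla_x+\alpha\cL)g_\alpha=0\,,\\
\cL g(v):=\int\big(g(v)+g(v_1)-g(v')-g(v_1')\big)\,dB\,.
\end{gathered}
\end{equation}

\subsection{Statement of the results}

\subsubsection{Low density limit}

\begin{Thm}\label{main}
Let $0<\gamma<1/2$. There is a constant $C=C(\beta,\gamma)$ such that, under \eqref{scaling} and \eqref{data},
\begin{equation}\label{main-est}
\sup_{t\in[0,T]}\Big\|\frac{f_N^{(1)}(t)}M-g_\alpha(t)\Big\|_2
\leq\min\Big(\frac{e^{C\alpha^2T^2}}{N^\gamma}\,,\;2e^{2\pi\alpha^2}\Big)\,\|g_0\|_{\rm Lip}\,.
\end{equation}
\end{Thm}

This contains \cite[Theorem 1.2]{BGSR}, with its dependence on $\alpha$ and $T$.

\begin{Cor}\label{cor}
Assume in addition that $\|g_0\|_{W^{1,\infty}}\leq C_1e^{C_1\alpha^2}$. There is a constant $C'=C'(\beta,C_1)$ such that
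$$
\sup_{t\in[0,T]}\big\|f_N^{(1)}(t)-Mg_\alpha(t)\big\|_{L^2(\D,dxdv)}
\leq\frac{T^2e^{C'\alpha^2}}{\log N}\leq\frac{T^2e^{C'\alpha^2}}{\sqrt{\log\log N}}\,.
$$
\end{Cor}

\begin{proof}
Take $\gamma=1/4$. If $8C\alpha^2T^2\leq\log N$, the first entry of the minimum in \eqref{main-est} is at most $N^{-1/8}\leq8/\log N$. Otherwise the second entry is at most $16C\alpha^2T^2e^{2\pi\alpha^2}/\log N$. The result follows since $M$ is bounded.
\end{proof}

\subsubsection{Hydrodynamic limits}

For data as in Corollary \ref{cor}, the right-hand side of \eqref{main-est} tends to zero whenever $\alpha T=o(\sqrt{\log N})$. In this range, any $L^2$ hydrodynamic limit of \eqref{LB} is also a limit of the particle system. Thus the acoustic limit of \cite{BGSR}, where $T$ is fixed, holds for $\alpha=o((\log N)^{1/2})$. The Stokes-Fourier limit, where $T$ is of order $\alpha$, holds for $\alpha=o((\log N)^{1/4})$. In \cite{BGSR} both require $\alpha\ll\sqrt{\log\log\log N}$.

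\section{Strategy of the proof}

By linearity we assume $\|g_0\|_{\rm Lip}\leq1$. We fix an exponent
$$
\tfrac12+\gamma<a<1\,.
$$
Constants $C$ depend only on $\beta,\gamma,a$, and $X\lesssim Y$ means $X\leq e^{C\alpha^2T^2}Y$.

\subsection{Adding two particles to the gas}

For any number $n$ of particles, let
$$
S(z_1,\dots,z_n):=\sum_{i=1}^ng_0(z_i)\,,\qquad G_t:=S\circ\Phi_t\ \text{ on }\cD^n\,,\qquad G_t:=0\ \text{ elsewhere}.
$$
Writing $\omega$ for the particles which are integrated out, we have
\begin{equation}\label{u}
u(t,z):=\frac{f_N^{(1)}(t,z)}{M(v)}=\cZ_N^{-1}\,\bE_{N-1}\big[G_t(\omega,z)\big]\,.
\end{equation}
The second marginal is likewise an average of $G_t(\omega,z,\bar z)$. To close the first BBGKY equation, we need this average to be almost a function of $z$ plus a function of $\bar z$. The defect is the average of
\begin{equation}\label{defect}
G_t(\omega,z,\bar z)-G_t(\omega,z)-G_t(\omega,\bar z)+G_t(\omega)\,.
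\end{equation}
By stationarity, each term has size about $\sqrt N$. Moreover \eqref{defect} vanishes unless the disturbances caused by $z$ and $\bar z$ interfere. Section \ref{sec-interference} shows that, apart from direct hits, this has probability of order at most $\eps^a$. Since $\sqrt N\eps^a\to0$, the equation closes (Section \ref{sec-closure}).

The main point is that three added particles have additive effects as soon as any two of them do. When a collision brings in a third particle, a union bound therefore takes us back to pairs. We obtain a linear inequality on a function of two particles, in place of a hierarchy, and its solutions do not blow up in finite time.

\medskip

Several ingredients come from earlier work. The bounds \eqref{partition} and \eqref{L2} below are taken from \cite{BGSR}, and Lemma \ref{geometry} is a crude form of the estimate given there for one recollision. We prove all three. Differences such as \eqref{defect} are standard for Poisson functionals \cite{LPS}. Duerinckx \cite{Duerinckx} used related differences to bound correlations in mean-field dynamics, and dynamics with and without one particle are also compared in \cite{BLB}. The observation that the empirical measure of hard spheres solves a quadratic equation is due to Bogolyubov \cite{Bogolyubov} (see \cite{PST}). Time-dependent Gaussian weights are classical, see for instance \cite{Ukai}. To our knowledge, Lemmas \ref{superposition} and \ref{closed}, and their use to close the hierarchy, are new.

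\subsection{Classical tools}

A subset of $\D^n$ is \emph{negligible} if it has zero Lebesgue measure and its trace on each contact surface $\{|x_i-x_j|=\eps\}$ has zero surface measure. For configurations in $\cD^n$, ``almost every'' is always meant in this sense. A configuration is \emph{regular} if its trajectory exists for all times, with finitely many collisions in bounded intervals, all binary, non-grazing and at distinct times. We quote three facts.

\begin{itemize}
\item[(F1)] Almost every configuration of $\cD^n$ is regular, and the flow preserves the restriction of $\bP_n$ to $\cD^n$; see \cite{Alexander} and \cite[Chapter 4]{CIP}. (The assertion on contact surfaces follows from the one for Lebesgue measure, since the trajectories issued from a set of positive surface measure sweep out a positive volume.)

\item[(F2)] On $L^2(M\,dv)$, the operator $\cL$ is self-adjoint and nonnegative, and differs from multiplication by $\int dB$ by a bounded operator; see \cite[Chapter 7]{CIP}. Consequently \eqref{LB} defines a contraction semigroup, and a weakly continuous $L^2$ solution of $(\partial_t+v\cdot\nabla_x+\alpha\cL)g=r$, in the sense of distributions, satisfies
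$$
\|g(t)\|_2\leq\|g(0)\|_2+\int_0^t\|r(s)\|_2\,ds\,.
$$

\item[(F3)] Hoeffding's inequality \cite{Hoeffding}: a sum of $n$ independent centered variables bounded by $1$ exceeds $\ell$ in absolute value with probability at most $2e^{-\ell^2/(2n)}$.
\end{itemize}

We also use Boltzmann's collision cylinder, in the following form. Follow $n$ particles, forward or backward in time. Let $c$ be either the center of one of them or a point in prescribed uniform motion, and let $j$ label a particle other than $c$. An \emph{encounter} consists of a regular initial configuration and a time $s>0$ at which particle $j$ arrives transversally at distance $\eps$ from $c$, with no other contact at that time. Just before the encounter, let $\nu$ be the direction of $x_j-c$, let $v$ and $v_1$ be the velocities of $c$ and of particle $j$, and let $\omega'$ be the configuration of the $n-1$ particles other than $j$.

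\begin{Lem}\label{cylinder}
An encounter is determined by $(s,\nu,v_1,\omega')$. In these variables, integration with respect to $\bP_n$ combined with summation over the encounter times becomes integration, over the set of encounters, with respect to
$$
\eps\,|(v_1-v)\cdot\nu|\,M(v_1)\,ds\,d\nu\,dv_1\,d\bP_{n-1}(\omega')\,.
$$
\end{Lem}

\begin{proof}
The first assertion holds because the flow is invertible. Split the encounters into countably many classes by choosing a rational $s_0<s$ such that no collision or encounter occurs in $[s_0,s)$. On each class, the change of variables is composed of the flow up to time $s_0$, which preserves $\bP_n$, and of a free flight, for which $dx_j=\eps|(v_1-v)\cdot\nu|\,ds\,d\nu$.
\end{proof}

\subsection{A priori estimates}

By \eqref{scaling} we have $\pi N\eps^2\leq1/2$. Placing the disks one at a time gives
\begin{equation}\label{partition}
\cZ_N\geq(1-\pi N\eps^2)^N\geq e^{-2\pi\alpha^2}\,.
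\end{equation}
Set $\Lambda:=\sqrt{8N\log N}$. By (F1) and (F3), for $n\leq N$, $k\geq1$ and $t\geq0$,
\begin{equation}\label{tail}
\bP_n\big(|G_t|>k\Lambda\big)\leq\bP_n\big(|S|>k\Lambda\big)\leq2N^{-4k^2}\,.
\end{equation}

\begin{Prop}\label{apriori}
For all $t\geq0$ and $h\in\R^2$,
\begin{align}
\|u(t)\|_2&\leq e^{2\pi\alpha^2}\,,\label{L2}\\
\|u(t,\cdot+h,\cdot)-u(t)\|_4&\lesssim\sqrt N\,|h|\,,\label{shift}\\
\|u(0)-g_0\|_\infty&\lesssim\Lambda\eps\,.\label{initial}
\end{align}
\end{Prop}

\begin{proof}
By translation invariance, $\bP_{n-1}\big((\omega,z)\in\cD^n\big)=\cZ_n$ for every $z$. Hence $\bE_nG_t=\bE_nG_0=0$, and $u(t)$ has zero mean. Symmetry and the Cauchy-Schwarz inequality give
$$
N\|u(t)\|_2^2=\cZ_N^{-1}\,\bE_N\Big[G_t\sum_{i=1}^Nu(t,z_i)\Big]\leq\cZ_N^{-1}\sqrt N\cdot\sqrt N\,\|u(t)\|_2\,,
$$
which proves \eqref{L2}.

By Jensen's inequality and (F1),
$$
\|u(t)\|_4\leq\cZ_N^{-1}(\bE_NS^4)^{1/4}\leq2\cZ_N^{-1}\sqrt N\,\|g_0\|_\infty\,.
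$$
The dynamics commutes with translations. Applying this bound to the centered datum $g_0(\cdot+h,\cdot)-g_0$ yields \eqref{shift}.

Finally, let $O_x$ be the event that some particle of $\omega$ lies within distance $\eps$ of $x$. Its probability is at most $\pi N\eps^2=\pi\alpha\eps$. Since $\bE_{N-1}G_0=0$,
$$
\cZ_N\big(u(0,z)-g_0(z)\big)=\bE_{N-1}\big[G_0\,(1-\indc_{O_x})\big]=-\bE_{N-1}\big[G_0\indc_{O_x}\big]\,.
$$
By \eqref{tail} and $|G_0|\leq N$, this is at most $\pi\alpha\eps\Lambda+2N^{-3}$ in absolute value, which proves \eqref{initial}.
\end{proof}

\section{Control of the interferences}\label{sec-interference}

In this section time runs along the backward flow. We denote by $\mu_s(Z)$ the sum of the Dirac masses at the particles of $\Phi_sZ$, so that $G_s(Z)=\int g_0\,d\mu_s(Z)$.

\begin{Def}[Interference]
Let $(\omega,z,\bar z)\in\cD^{n+2}$, and assume that the four configurations below are regular. We say that $z$ and $\bar z$ interfere in $\omega$ by time $t$ if, for some $s\in[0,t]$,
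\begin{equation}\label{interference}
\mu_s(\omega,z,\bar z)-\mu_s(\omega,z)\neq\mu_s(\omega,\bar z)-\mu_s(\omega)\,.
\end{equation}
For $q=(z,\bar z)\in\D^2$, let $p_n(t,q)$ be the $\bP_n$-measure of the set of such $\omega$. In particular $p_n(t,q)=0$ if $q\notin\cD^2$.
\end{Def}

For a pair $q=(z,\bar z)=(x,v,\bar x,\bar v)$ we set
$$
q^s:=(x-sv,v,\bar x-s\bar v,\bar v)\,,\quad E(q):=|v|^2+|\bar v|^2\,,\quad\sigma(q):=1+|v-\bar v|^{-a}\,.
$$
The set of direct hits, which contains the overlapping pairs, is
$$
\cR:=\big\{q\in\D^2\ :\ |x-\bar x-s(v-\bar v)|\leq\eps\ \text{ for some }s\in(0,T]\big\}\,.
$$

\begin{Prop}\label{prop-interference}
For $n\leq N$, almost every $q\in\cD^2$ and all $t\in[0,T]$,
$$
p_n(t,q)\lesssim\indc_\cR(q)+\eps^a\sigma(q)\,e^{\beta E(q)/8}\,.
$$
\end{Prop}

\subsection{A superposition principle}

\begin{Lem}\label{superposition}
Let $(\omega,z_1,z_2,z_3)\in\cD^{n+3}$. Assume that the eight configurations $(\omega,(z_i)_{i\in A})$, $A\subset\{1,2,3\}$, are regular. If no two of $z_1,z_2,z_3$ interfere in $\omega$ by time $t$, then for all $s\in[0,t]$
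\begin{equation}\label{additive}
\mu_s(\omega,z_1,z_2,z_3)-\mu_s(\omega)=\sum_{i=1}^3\big(\mu_s(\omega,z_i)-\mu_s(\omega)\big)\,.
\end{equation}
\end{Lem}

\begin{proof}
Write $\mu_s^A:=\mu_s(\omega,(z_i)_{i\in A})$. By assumption, the identity
\begin{equation}\label{affine}
\mu^A=\mu^\emptyset+\sum_{i=1}^3\indc_{i\in A}\,\big(\mu^{\{i\}}-\mu^\emptyset\big)
\end{equation}
holds on $[0,t]$ when $|A|\leq2$. For $|A|=3$ it is therefore equivalent to the vanishing of $m_s:=\sum_A(-1)^{|A|}\mu_s^A$. Clearly $m_0=0$. The eight systems have finitely many collision times in $(0,t]$, and between these times $m_s$ is freely transported. It remains to show that $m_{s^-}=0$ implies $m_s=0$.

If $z$ and $\bar z$ are in contact, let $J(z,\bar z):=\delta_{z'}-\delta_z$, where $z'$ is the state of $z$ after scattering with $\bar z$. Otherwise let $J(z,\bar z):=0$. In each of the eight systems,
$$
\mu_s^A-\mu_{s^-}^A=\iint J(z,\bar z)\,\mu_{s^-}^A(dz)\,\mu_{s^-}^A(d\bar z)\,.
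$$
If $m_{s^-}=0$, then \eqref{affine} holds at time $s^-$ for every $A$. The jump is then a polynomial of degree at most two in the three variables $\indc_{i\in A}$. Each monomial misses one of the variables, so its alternating sum over $A$ vanishes. Hence $m_s=0$.
\end{proof}

\subsection{A closed inequality}

Given $q=(z,\bar z)$ and collision parameters $(\nu,v_1)$, we use \eqref{scattering} to define
$$
y:=(x+\eps\nu,v_1)\,,\qquad z':=(x,v')\,,\qquad y':=(x+\eps\nu,v_1')\,,
$$
and the pairs
\begin{equation}\label{pairs}
\begin{gathered}
q_1:=(y,\bar z)\,,\qquad q_2:=(z',\bar z)\,,\qquad q_3:=(y',\bar z)\,,\\
q_4:=(z',y')\,,\qquad q_5:=\big(z,(x-\eps\nu,v_1)\big)\,.
\end{gathered}
\end{equation}
The pairs $q_4,q_5$ do not depend on $\bar z$. They are in contact, and precollisional when $(v_1-v)\cdot\nu>0$. The last one is needed only in Section \ref{sec-closure}. For a symmetric function $\varphi\geq0$ on $\D^2$, set
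$$
\cK\varphi(q):=\sum_{i=1}^4\int\varphi(q_i)\,dB\ +\ \text{(the same with $z$ and $\bar z$ exchanged)}\,.
$$

\begin{Rmk}\label{null}
Whether $q$ ranges over the interior of $\cD^2$ or over its contact surface, the map $(q,s)\mapsto q^s$ is a submersion. For fixed $\nu$, scattering is a linear isometry. By Fubini's theorem, for almost every $q$, the pairs $(q^s)_i$ therefore avoid a given negligible set for almost all $(s,\nu,v_1)$. For the same reason, by {\rm(F1)}, all the configurations in the next proof may be assumed regular.
\end{Rmk}

\begin{Lem}\label{closed}
For $1\leq n\leq N$, almost every $q\in\cD^2\setminus\cR$ and all $t\in[0,T]$,
\begin{equation}\label{closed-ineq}
p_n(t,q)\leq\alpha\int_0^t\big[\cK p_{n-1}(t-s,\cdot)\big](q^s)\,ds\,.
\end{equation}
\end{Lem}

\begin{proof}
Suppose that the particles of $q$ interfere in $\omega$ by time $t$. Let $s$ be the first time at which one of them collides, in the system of $n+2$ particles. Before time $s$, both move freely and the background follows its own flow, in all four systems of \eqref{interference}. Hence $s\leq t$. Since $q\notin\cR$, the collision is with a background particle $j$. By symmetry we may treat the case where it involves the first particle of $q$.

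Write $q^s=(z,\bar z)$. Let $y=(x+\eps\nu,v_1)$ be the state of particle $j$ just before the collision, so that $(v_1-v)\cdot\nu>0$. Let $\omega'$ be the configuration of the other $n-1$ background particles. At time $s$ the four systems are
$$
(\omega',z',y',\bar z)\,,\qquad(\omega',z',y')\,,\qquad(\omega',y,\bar z)\,,\qquad(\omega',y)\,.
$$
Thus, for some $\tau\in[0,t-s]$,
\begin{equation}\label{restart}
\mu_\tau(\omega',z',y',\bar z)-\mu_\tau(\omega',z',y')\neq\mu_\tau(\omega',y,\bar z)-\mu_\tau(\omega',y)\,.
\end{equation}
It follows that one of the four pairs $(y,\bar z)$, $(z',\bar z)$, $(y',\bar z)$, $(z',y')$ interferes in $\omega'$ by time $t-s$. Otherwise both sides of \eqref{restart} would equal $\mu_\tau(\omega',\bar z)-\mu_\tau(\omega')$: the right-hand side by definition, and the left-hand side by Lemma \ref{superposition}.

Now $(\omega,s)$ is an encounter, for the flow of the background alone, of particle $j$ with a point in uniform motion. We apply Lemma \ref{cylinder} and drop the condition that there was no earlier encounter. The measure of the corresponding set of $\omega$ is then at most
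$$
\eps\int_0^tds\sum_{i=1}^4\int p_{n-1}\big(t-s,(q^s)_i\big)\,dB\,.
$$
Summing over $j$ and over the two particles of $q$ gives \eqref{closed-ineq}, because $n\eps\leq\alpha$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-interference}}

The only geometric input concerns one scattering followed by free motion. It is proved in Appendix \ref{appendix}.

\begin{Lem}\label{geometry}
With the notation \eqref{pairs},
\begin{align}
\int\sigma(q_i)\,e^{\beta|v_1|^2/8}\,dB&\leq C(1+|v|)\,,&&1\leq i\leq5\,,\label{geo1}\\
\int\indc_\cR(q_i)\,dB&\leq C\eps^aT^2\,\frac{(1+|v|+|\bar v|)^4}{|x-\bar x|^a}\,,&&i=1,2,3\,,\label{geo2}\\
\int\indc_\cR(q_i)\,dB&\leq C\eps^aT^2(1+|v|)^4\,,&&i=4,5\,.\label{geo3}
\end{align}
Moreover,
\begin{equation}\label{geo4}
\int_0^T|x-\bar x-s(v-\bar v)|^{-a}\,ds\leq CT\sigma(q)\,.
\end{equation}
\end{Lem}

For $\lambda>0$ and $t\in[0,T]$, introduce the weight
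$$
W_t(q):=\exp\Big(\lambda t+\frac\beta{16}\Big(1+\frac tT\Big)E(q)\Big)\,.
$$
It is invariant under free transport. Conservation of energy gives $E(q_i)\leq E(q)+|v_1|^2$, hence $W_t(q_i)\leq W_t(q)e^{\beta|v_1|^2/8}$. Also $(1+|v|+|\bar v|)^4\leq CW_t(q)$. By \eqref{geo2}--\eqref{geo4} and by \eqref{geo1} respectively, there is a constant $C_0$, independent of $\lambda$, such that
\begin{align}
\alpha\int_0^t\cK\indc_\cR(q^s)\,ds&\leq C_0\alpha T^3\eps^a\sigma(q)W_t(q)\,,\label{source}\\
\alpha\int_0^t\cK(\sigma W_{t-s})(q^s)\,ds&\leq C_0\alpha\big(1+\sqrt{E(q)}\big)\int_0^tW_{t-s}(q)\,ds\label{contraction}\\
&\leq\frac{C_0\alpha\big(1+\sqrt{E(q)}\big)}{\lambda+\beta E(q)/(16T)}\,W_t(q)\,.\notag
\end{align}
Choose $\lambda:=2C_0\alpha+16C_0^2\alpha^2T/\beta$. By the inequality of arithmetic and geometric means, the last fraction is at most $1/2$.

We claim that, for $n\leq N$, almost every $q\in\cD^2$ and all $t\in[0,T]$,
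\begin{equation}\label{induction}
p_n(t,q)\leq\indc_\cR(q)+2C_0\alpha T^3\eps^a\sigma(q)W_t(q)\,.
\end{equation}
On $\cR$ this holds because $p_n\leq1$. Outside $\cR$ we have $p_0=0$, and we argue by induction on $n$. Insert the bound for $p_{n-1}$ into \eqref{closed-ineq}, as Remark \ref{null} allows. Since $\sigma\geq1$, estimates \eqref{source} and \eqref{contraction} each contribute at most half of the last term in \eqref{induction}. This proves the claim. As $\lambda T\leq C\alpha^2T^2$, Proposition \ref{prop-interference} follows.\qed

\section{Closure of the first BBGKY equation}\label{sec-closure}

The tail bound \eqref{tail} says nothing on contact surfaces, where the collision operator is evaluated. We therefore truncate, and set
$$
H_t:=\max\big(-3\Lambda,\min(G_t,3\Lambda)\big)\,.
$$
Like $G_t$, this function is transported by the flow. Define
$$
u_1(t,z):=\cZ_N^{-1}\bE_{N-1}\big[H_t(\omega,z)\big]\,,\qquad u_2(t,z,\bar z):=\cZ_N^{-1}\bE_{N-2}\big[H_t(\omega,z,\bar z)\big]\,.
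$$
Then $|u_1|+|u_2|\lesssim\Lambda$, and Jensen's inequality with \eqref{tail} gives
\begin{equation}\label{truncation}
\|u(t)-u_1(t)\|_4\leq\cZ_N^{-1}N\,\bP_N\big(|G_t|>3\Lambda\big)^{1/4}\lesssim N^{-8}\,.
\end{equation}

\begin{Prop}\label{prop-closure}
The function $u_1$ is weakly continuous in time and satisfies
$$
(\partial_t+v\cdot\nabla_x+\alpha\cL)u_1=r\,,\qquad\text{with}\quad\sup_{t\in[0,T]}\|r(t)\|_2\lesssim\Lambda\eps^a\,.
$$
\end{Prop}

\subsection{Structure of the second marginal}

We fix $t\in[0,T]$ and omit it from the notation. Let
$$
\kappa(z):=\bP_{N-2}\big(|G(\omega,z)|>\Lambda\big)\,.
$$
By \eqref{tail}, $\|\kappa\|_4^4\leq\|\kappa\|_1\leq2N^{-4}$, so $\|\kappa\|_4\leq2\eps$.

\begin{Lem}\label{chaos}
There is a number $c=c(t)$ such that
$$
u_2(z,\bar z)=u_1(z)+u_1(\bar z)+c+\rho(z,\bar z)\,,
$$
where, for almost every $q=(z,\bar z)\in\cD^2$,
\begin{equation}\label{rho}
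|\rho(q)|\lesssim\Lambda\Big(\indc_\cR(q)+\eps^a\sigma(q)e^{\beta E(q)/8}+\kappa(z)+\kappa(\bar z)\Big)\,.
\end{equation}
\end{Lem}

\begin{proof}
For $\omega\in\D^{N-2}$, let
$$
\Delta:=H(\omega,z,\bar z)-H(\omega,z)-H(\omega,\bar z)+H(\omega)\,,
$$
so that $|\Delta|\leq12\Lambda$. For $q\in\cD^2$, consider the following events:
\begin{itemize}
\item a particle of $\omega$ lies within distance $\eps$ of $x$ or $\bar x$;
\item $z$ and $\bar z$ interfere in $\omega$ by time $t$;
\item one of $|G(\omega,z)|$, $|G(\omega,\bar z)|$, $|G(\omega)|$ exceeds $\Lambda$.
\end{itemize}
Outside these events, $\Delta=0$ almost surely. Indeed, either $\omega\notin\cD^{N-2}$ and all four terms vanish, or $(\omega,z,\bar z)\in\cD^N$ and
$$
G(\omega,z,\bar z)=G(\omega,z)+G(\omega,\bar z)-G(\omega)\in[-3\Lambda,3\Lambda]\,,
$$
so that no term is affected by the truncation. The three events have total probability at most
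$$
2\pi\alpha\eps+p_{N-2}(t,q)+\kappa(z)+\kappa(\bar z)+2N^{-4}\,.
$$
By Proposition \ref{prop-interference}, the function $\rho_0:=\cZ_N^{-1}\bE_{N-2}\Delta$ satisfies \eqref{rho}. It does so for overlapping pairs too, since they belong to $\cR$. By construction,
$$
u_2(z,\bar z)=\psi(z)+\psi(\bar z)+\rho_0(z,\bar z)\,,\qquad
\psi(z):=\cZ_N^{-1}\bE_{N-2}\big[H(\omega,z)-\tfrac12H(\omega)\big]\,.
$$
Integrating against $M(\bar v)\,d\bar z$, we get
$$
u_1(z)=\psi(z)+\int\psi M\,d\bar z+\rho_1(z)\,,\qquad\rho_1(z):=\int\rho_0(z,\bar z)M(\bar v)\,d\bar z\,.
$$
Since $\int\indc_\cR\,d\bar x\leq\pi\eps^2+2\eps T|v-\bar v|$ and $\int\sigma(q)e^{\beta|\bar v|^2/8}M(\bar v)\,d\bar v\leq C$, we have
$$
|\rho_1(z)|\lesssim\Lambda\big(\eps^ae^{\beta|v|^2/8}+\kappa(z)\big)\,.
$$
The lemma follows with $c:=-2\int\psi M\,dz$ and $\rho:=\rho_0-\rho_1(z)-\rho_1(\bar z)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-closure}}

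\noindent{\bf Step 1.} \emph{The first BBGKY equation.} We have
\begin{equation}\label{BBGKY}
(\partial_t+v\cdot\nabla_x)u_1=(N-1)\eps\int\big(u_2(q_4)-u_2(q_5)\big)\,dB\,.
\end{equation}
We recall the derivation, to check that \eqref{BBGKY} holds with the values of $u_2$ on the contact surface defined above. Let $\varphi\in C_c^1([0,T]\times\D)$. Along a forward trajectory $Z(s)$, the increment of $\varphi(s,z_1(s))$ is the integral of $(\partial_s+v\cdot\nabla_x)\varphi$ plus the jumps at the collisions of particle $1$. Multiply this identity by $\cZ_N^{-1}H_s(Z(s))$, which does not depend on $s$, and integrate with respect to $\bP_N$. By (F1), and Lemma \ref{cylinder} applied to each of the $N-1$ possible partners,
\begin{align*}
\Big[\int\varphi\,u_1M\,dz\Big]_0^t={}&\int_0^t\!\!\int u_1\,(\partial_s+v\cdot\nabla_x)\varphi\;M\,dz\,ds\\
&+(N-1)\eps\int_0^t\!\!\iint u_2(q_5)\big(\varphi(z')-\varphi(z)\big)\,dB\,M\,dz\,ds\,.
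\end{align*}
The involution $(v,v_1,\nu)\mapsto(v',v_1',-\nu)$ preserves $dB\,M(v)dv$ and turns $u_2(q_5)\varphi(z')$ into $u_2(q_4)\varphi(z)$. This proves \eqref{BBGKY}, as well as the weak continuity of $u_1$.

\medskip

\noindent{\bf Step 2.} \emph{The remainder.} Insert Lemma \ref{chaos} into \eqref{BBGKY}. The constant $c$ cancels and $(N-1)\eps=\alpha-\eps$, so
$$
r=\eps\cL u_1+(\alpha-\eps)(r_1+r_2)\,,
$$
with
\begin{align*}
r_1&:=\int\big(u_1(x+\eps\nu,v_1')-u_1(x,v_1')-u_1(x-\eps\nu,v_1)+u_1(x,v_1)\big)\,dB\,,\\
r_2&:=\int\big(\rho(q_4)-\rho(q_5)\big)\,dB\,.
\end{align*}
Since $|\cL u_1|\lesssim\Lambda(1+|v|)$, we have $\|\eps\cL u_1\|_2\lesssim\Lambda\eps$.

Let $\tilde v$ be any of $v,v_1,v',v_1'$. For fixed $\nu$, it has law $M$ when $(v,v_1)$ has law $M\otimes M$. The inequalities of Minkowski and H\"older therefore give, for any family $(\psi_\nu)$ of functions on $\D$,
\begin{equation}\label{holder}
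\Big\|\int\psi_\nu(x,\tilde v)\,dB\Big\|_2\leq C\sup_\nu\|\psi_\nu\|_4\,.
\end{equation}
With \eqref{shift} and \eqref{truncation}, this yields $\|r_1\|_2\lesssim\sqrt N\eps$.

For $r_2$ we use \eqref{rho}. By \eqref{holder}, the terms involving $\kappa$ have norm $\lesssim\Lambda\eps$. By \eqref{geo3} and \eqref{geo1}, the other two terms are bounded pointwise, up to a factor $e^{C\alpha^2T^2}$, by
$$
\Lambda\eps^a(1+|v|)^4e^{\beta|v|^2/8}\,.
$$
The norm $\|\cdot\|_2$ of this function is at most $C\Lambda\eps^a$. Hence $\|r\|_2\lesssim\Lambda\eps^a$.\qed

\section{End of the proof of Theorem \ref{main}, and open problems}

\subsection{Proof of Theorem \ref{main}}

Apply (F2) to $u_1-g_\alpha$. By Proposition \ref{prop-closure}, \eqref{initial} and \eqref{truncation}, for $t\in[0,T]$,
$$
\|u(t)-g_\alpha(t)\|_2\leq\|u(t)-u_1(t)\|_2+\|u_1(0)-g_0\|_2+\int_0^t\|r(s)\|_2\,ds\lesssim\Lambda\eps^a\,.
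$$
Since $a>\frac12+\gamma$,
$$
\Lambda\eps^a=\alpha^aN^{\frac12-a}\sqrt{8\log N}\leq C\alpha N^{-\gamma}\,,
$$
which gives the first bound in \eqref{main-est}. The second follows from \eqref{L2} and $\|g_\alpha(t)\|_2\leq\|g_0\|_2\leq1$.\qed

\subsection{Open problems}

\noindent\emph{Higher dimensions.}
Lemmas \ref{superposition} and \ref{closed} do not rely on the dimension. The conclusion does, through \eqref{partition} and through the smallness of $\sqrt N\eps^a$. To recover the results of \cite{BGSS,LeBihan} in this way, one would need a better bound than $\sqrt N$ on \eqref{defect} when an interference occurs.

\medskip

\noindent\emph{Rates and time scales.}
The same factor $\sqrt N$ limits our rate to $N^{-1/2+o(1)}$, whereas we expect $N^{-1+o(1)}$. It would also be interesting to reach times which are a power of $N$. This seems to require cancellations that the positive operator $\cK$ ignores.

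\appendix

\section{Geometrical estimates}\label{appendix}

We prove Lemma \ref{geometry}. Let $w$ be the relative velocity of the pair $q_i$. For $i=1,\dots,5$, it equals
$$
v_1-\bar v\,,\qquad v'-\bar v\,,\qquad v_1'-\bar v\,,\qquad v'-v_1'\,,\qquad v-v_1\,.
$$
Fix a unit vector $\eta$. For fixed $\nu$, the quantity $w\cdot\eta$ is an affine function of $v_1$. By \eqref{scattering}, the length $\ell$ of its gradient is, in the five cases,
$$
1\,,\qquad|\eta\cdot\nu|\,,\qquad|\eta\cdot\nu^\perp|\,,\qquad1\,,\qquad1\,.
$$
Integrating first in the direction of this gradient, and using $a<1$ twice, we obtain
\begin{equation}\label{average}
\iint|w\cdot\eta|^{-a}e^{-\beta|v_1|^2/4}\,dv_1\,d\nu\leq C\int\ell^{-a}\,d\nu\leq C\,,
\end{equation}
uniformly in $\eta,v,\bar v$. This proves \eqref{geo1}, because $|w|\geq|w\cdot\eta|$ and
$$
e^{\beta|v_1|^2/8}\,dB\leq C(1+|v|)\,e^{-\beta|v_1|^2/4}\,dv_1\,d\nu\,.
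$$

Next, suppose that $q_i\in\cR$ and $(v_1-v)\cdot\nu>0$. Then $|\xi-sw|\leq2\eps$ for some $s\in(0,T]$ and some $\xi\in\Xi\subset\R^2$, where
$$
\Xi:=x-\bar x+\Z^2\quad\text{if }i\leq3\,,\qquad\Xi:=\Z^2\setminus\{0\}\quad\text{if }i=4,5\,.
$$
For $i\leq3$, this holds because the relative position of $q_i$ is within $\eps$ of $x-\bar x$, which we may assume to be nonzero. For $i=4,5$, the point $\xi=0$ is excluded because a precollisional pair in contact separates in backward time.

It follows that $|\xi|\leq T|w|+1$ and $|w\cdot\eta_\xi|\leq2\eps|w|/|\xi|$, where $\eta_\xi:=\xi^\perp/|\xi|$. Therefore, for $w\neq0$,
$$
\indc_\cR(q_i)\leq\sum_{\xi\in\Xi}\Big(\frac{T|w|+2}{1+|\xi|}\Big)^2\Big(\frac{2\eps|w|}{|\xi|\,|w\cdot\eta_\xi|}\Big)^a\,.
$$
The sum $\sum_{\xi\in\Xi}|\xi|^{-a}(1+|\xi|)^{-2}$ is at most $C|x-\bar x|^{-a}$ if $i\leq3$, and at most $C$ if $i=4,5$. Moreover $|w|\leq|v|+|\bar v|+|v_1|$, where $\bar v$ can be omitted if $i=4,5$. Integrating with respect to $dB$ and applying \eqref{average} to each $\eta_\xi$ gives \eqref{geo2} and \eqref{geo3}.

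Finally, to prove \eqref{geo4} we may assume $v\neq\bar v$. Choose a coordinate $k$ such that $\theta:=|(v-\bar v)_k|\geq|v-\bar v|/2$, and bound the distance on $\T^2$ from below by the distance in that coordinate. The integral of $\operatorname{dist}(\cdot,\Z)^{-a}$ over an interval of length $L$ is at most $C(L+L^{1-a})$. The left-hand side of \eqref{geo4} is thus at most
$$
\frac C\theta\big(T\theta+(T\theta)^{1-a}\big)\leq CT\big(1+|v-\bar v|^{-a}\big)\,.
$$
This completes the proof of Lemma \ref{geometry}.\qed

\end{document}
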